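\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\p}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\z}{\mathbb Z}
\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\ch}{\operatorname{CH}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\chr}{\operatorname{char}}
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1.} \itshape}{\par\medskip}
\newenvironment{demo}[1]{\par\medskip\noindent{\it #1.} }{\par\medskip}

\title{Nonrational hypersurfaces and covers in every dimension and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This article gives a criterion for nonrationality which uses only valuations and therefore does not depend on the characteristic. It is then applied to hypersurfaces and cyclic covers of fixed degree and arbitrary dimension.

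The first nonrational Fano hypersurfaces of arbitrarily large dimension $n$ were found in \cite{Kollar95}, in degrees above roughly $2n/3$. Conic bundles and families of cubic surfaces were treated in \cite{Kollar96}. The specialization method of \cite{Voisin15, CTP16} led to the failure of stable rationality in a similar range \cite{Totaro16}, and then to logarithmic bounds \cite{Schreieder19, Schreieder21}; see also \cite{NO22, LS24, Ottem26}. Recently the dependence on $n$ was removed:

\begin{claim}{1.1 Theorem {\rm (\cite{Hotchkiss26} for $d\geq 5$, \cite{BBPZ26} for $d=4$)}}
Let $k$ be an uncountable algebraically closed field with $\chr k\neq 2$. A very general hypersurface of degree $d\geq 4$ and positive dimension over $k$ has no decomposition of the diagonal. \qed
\end{claim}

The proof in \cite{Hotchkiss26} rests on Pfister forms and on Galois cohomology with $\z/2$ coefficients. Two questions remain. What happens in characteristic 2? And how far are these hypersurfaces from being rational? A natural measure is the torsion order $\tor(X)$, recalled in (1.7). It equals 1 if $X$ is stably rational, and it divides the degree of every unirational parametrization. The main result is the following.

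\begin{claim}{1.2 Theorem}
Let $k$ be an uncountable algebraically closed field of any characteristic and $Y\subset\p^M_k$ a smooth projective variety of dimension at least $3$. Let $X\subset Y$ be the intersection with a very general hypersurface of degree $d$.

Then $\tor(X)$ is divisible by every positive integer $e\leq d/2$.
\end{claim}

Here $e$ may be composite, and it may be divisible by the characteristic.

\begin{claim}{1.3 Corollary}
Let $X$ be a very general hypersurface of degree $d\geq 4$ and dimension at least $2$, in any characteristic. Then $X$ has no decomposition of the diagonal, so it is neither stably rational nor retract rational. The degree of every generically finite dominant map $\p^{\dim X}\dashrightarrow X$ is divisible by
$$\operatorname{lcm}(1,2,\dots,\lfloor d/2\rfloor).$$
The same holds for very general complete intersections with one equation of degree $d$. \qed
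\end{claim}

\begin{demo}{1.3.1 Remarks}
(1.3.1.1) For hypersurfaces, the case $e=2$, $\chr k\neq 2$ is (1.1). Theorem (1.1) is not used below. In characteristic 2 the results known to me cover only finitely many dimensions for each degree.

(1.3.1.2) For a Fano hypersurface of dimension $n$, $\tor(X)$ divides $d!$ \cite{CL17}. By \cite{Schreieder21}, for very general $X$ it is divisible by $e$ if $e$ is invertible in $k$ and $e\leq d-\log_2n$. That bound is better than (1.2) when $n<2^{d/2}$, and it gives nothing when $n>2^d$. For related recent work on ruledness see \cite{Fiammengo26}.
\end{demo}

The covers of \cite{Kollar96} can be handled in the same way.

\begin{claim}{1.4 Theorem}
Let $k$ be as in (1.2), $m\geq 3$ and $e\geq 2$. Then $e$ divides the torsion order of the following varieties:

(1.4.1) a cyclic cover $X_{ae,e}\to\p^m\times\p^{e-1}$ of degree $e$, branched along a very general divisor of bidegree $(ae,e)$, where $a\geq 2$ and $\chr k\nmid e$;

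(1.4.2) a very general hypersurface of bidegree $(c,e)$ in $\p^m\times\p^e$, where $c\geq 2e$.
\end{claim}

\begin{demo}{1.4.3 Remark}
For $e=2,3$ these are the conic bundles and the families of cubic surfaces of \cite{Kollar96}, where $ae>m+1$, resp.\ $c\geq m+e+1$, was assumed. For double covers the bound $a\geq 2$ is optimal. Indeed, $X_{2,2}\to\p^1$ is a quadric bundle, so it is rational by Tsen's theorem. Other complete intersections in products of projective spaces are studied in \cite{LX26}.
\end{demo}

\begin{demo}{1.5 What is not proved}
The method says nothing about cubic hypersurfaces. It also does not decide whether the varieties in (1.3--4) are unirational. It only restricts the degrees of the parametrizations.
\end{demo}

\begin{demo}{1.6 Outline of the proof}
We work over an algebraically closed valued field $K$, and extend it to a field $L$ whose value group has $r$ additional generators. Given functions $z_1,\dots,z_r$ on $X$ and a point $x\in X(L)$, the valuations of the $z_i(x)$ have an integral determinant. Suppose that $X$ contains a bounded region such that the determinant is divisible by $e$ near its boundary. Section 3 shows that adding up the determinants over the points in the region gives a homomorphism $\ch_0(X_L)\to\z/e$. The proof uses the balancing condition for tropical curves, which is recalled in Section 2.

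Such regions come from equations whose terms have the shape (monomial in $z$)$\cdot$($e$-th power). If two such terms cancel, then $e$ divides the determinant. If they do not cancel, then each term is small. This is the valuation theoretic form of the anisotropy exploited in \cite{Schreieder19, Schreieder21}. The idea that anisotropy lets a single equation of bounded degree impose many inequalities is taken from \cite{Hotchkiss26}.

In Section 4 the $e$-th powers are powers of quadrics $q_1,q_2,\dots$. Multiplying them by monomials raises the degree above $2e$. However, the $j$-th product has degree at most $2e$ modulo $q_{j-1}$, and $q_{j-1}$ is already forced to be extremely small. Section 5 adds the variables needed for (1.4).
\end{demo}

\begin{demo}{1.7 Terminology}
Let $X$ be a smooth projective variety over an algebraically closed field. Its {\it torsion order} $\tor(X)$ is the least $N>0$ such that $N$ times the diagonal is rationally equivalent to $X\times Z_1+Z_2$. Here $Z_1$ is a zero-cycle and $Z_2$ does not dominate the first factor. If there is no such $N$, we regard $\tor(X)$ as divisible by every integer. The following facts hold in every characteristic; see \cite{CL17, Schreieder19, Schreieder21}.

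(1.7.1) $\tor(X)$ kills the degree zero part of $\ch_0(X_L)$ for every field extension $L$.

(1.7.2) $\tor(X)=1$ if $X$ is retract rational, and $\tor(X)$ divides the degree of every unirational parametrization.

(1.7.3) In a smooth projective family over an irreducible $k$-variety, the torsion order of any geometric fiber divides that of a very general fiber.
\end{demo}

\section{Valuations and tropical curves}

Fix $e\geq 2$. Let $K$ be the completion of the algebraic closure of $k((t))$, with valuation $v$ normalized by $v(t)=1$. Its value group is $\q$. Fix a real number $T>1$ and set $|x|=T^{-v(x)}$. A {\it valued field} always means a field $E\supset K$ with a real valuation extending $v$. We write
$$\Gamma_E=v(E^*)/\q .$$
This is a torsion free abelian group.

\begin{demo}{2.1 Definition}
A tuple $z=(z_1,\dots,z_r)\in(E^*)^r$ is {\it degenerate} if there is a vector $\alpha\in\z^r$ such that
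$$\gcd(\alpha_1,\dots,\alpha_r,e)=1\quad\text{and}\quad \textstyle\sum\alpha_iv(z_i)\in e\Gamma_E .$$
\end{demo}

\begin{claim}{2.2 Lemma}
(2.2.1) If $z$ is degenerate, then $v(z_1)\wedge\dots\wedge v(z_r)\in e\bigwedge^r\Gamma_E$.

(2.2.2) If $z$ is not degenerate, then the $v(z_i)$ are linearly independent in $\Gamma_E$.
\end{claim}

\begin{proof}
Substituting $\sum\alpha_jv(z_j)$ for $v(z_i)$ multiplies the wedge product by $\alpha_i$. So its class modulo $e$ is killed by $e$ and by every $\alpha_i$. This proves (2.2.1). Since $\Gamma_E$ is torsion free, any linear relation can be divided by the gcd of its coefficients. This proves (2.2.2).
\end{proof}

\begin{demo}{2.3 Notation}
Given $r\geq 1$, choose real numbers $0<\tau_1,\dots,\tau_r<1/(e+2)$ which are linearly independent modulo $\q$. Let $L$ be the completion of $K(t_1,\dots,t_r)$ for the monomial valuation with $v(t_i)=\tau_i$. Then the $\tau_i$ are a basis of $\Gamma_L$. The value group of $\bar L$ is
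$$\Lambda=\q+\q\tau_1+\dots+\q\tau_r .$$
For $\gamma\in\Lambda$, let $[\gamma]\in\q^r$ be the column vector of the coefficients of $\tau_1,\dots,\tau_r$.
\end{demo}

We need the basic properties of the tropicalization of a curve.

\begin{claim}{2.4 Proposition}
Let $C$ be a regular, integral, projective curve over $L$. Let $f_1,\dots,f_l\in L(C)^*$, not all algebraic over $L$. Then there is a finite graph $\mathcal T\subset\R^l$ with vertices in $\Lambda^l$, whose edges are segments and rays of rational slope and carry positive integral weights $\mu$, with the following properties. Here $\nu$ denotes a primitive integral vector along an edge.

(2.4.1) At every vertex, $\sum\mu\nu=0$, the sum being over the outgoing edges.

(2.4.2) Every closed point $y\in C$ at which some $f_i$ has a zero or a pole determines a ray, along which the $i$-th coordinate tends to $v(f_i(y))\in[-\infty,\infty]$. For every ray, directed to infinity,
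$$\mu\nu=\sum_y\,[L(y):L]\cdot(\ord_yf_1,\dots,\ord_yf_l),$$
where $y$ runs through the points which determine this ray.

(2.4.3) Let $w$ be a point on an edge with $w_i\notin\Lambda$, so that $\nu_i\neq 0$. Then
$$\mu|\nu_i|=\sum_\xi n_\xi .$$
Here $\xi$ runs through the valuations of $L(C)$ which extend that of $L$ and satisfy $\xi(f_j)=w_j$ for every $j$. The number $n_\xi$ is the degree of the henselization of $(L(C),\xi)$ over that of $L(f_i)$.
\end{claim}

\begin{proof}
These are standard facts for a smooth curve over the completed algebraic closure of $L$ \cite{BPR13, BPR16}. The $v(f_i)$ are piecewise affine and harmonic on a skeleton of the punctured curve. Their slopes towards a puncture are the orders of vanishing. The local degree of $f_i$ along an edge of nonzero slope is the absolute value of the slope. The graph $\mathcal T$ is the image of the skeleton, and $\mu\nu$ is the sum of the slope vectors of the edges lying over a given edge.

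In general, apply this to the normalizations of the components of the base change of $C$, and add up the resulting weighted graphs with the multiplicities of the components. Since $L$ is complete, conjugate points determine the same ray. This gives (2.4.1--2).

For (2.4.3), note that every such $\xi$ induces the monomial valuation $f_i\mapsto w_i$ on $L(f_i)$. The number $\mu|\nu_i|$ counts, with multiplicity, those points of the geometric generic fiber of $f_i$ which have tropicalization $w$. Exactly $n_\xi$ of them induce $\xi$.
\end{proof}

We also use that the ramification index of a finite extension of henselian fields divides its degree.

\section{A nonrationality criterion}

\begin{demo}{3.1 Definition}
Let $X$ be a projective variety over $K$. Consider an open affine subset $U\subset X$, units $z_1,\dots,z_r$ on $U$, and generators $g_1,\dots,g_l$ of the $K$-algebra $\mathcal O(U)$. For a point $x$ of $U$ with values in a valued field, set $\|x\|=\max_j|g_j(x)|$. These data form a {\it trap of order $e$} if the following two conditions hold.

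(3.1.1) If $E$ is a valued field, $x\in U(E)$, $\|x\|\leq 1$ and $z(x)$ is not degenerate, then $\|x\|\leq T^{-1}$.

(3.1.2) There is an $x_1\in U(L)$ with $\|x_1\|\leq 1$ and $v(z_i(x_1))=\tau_i$ for every $i$.
\end{demo}

For a closed point $x\in U_L$ set
$$D(x)=\det\bigl([v(z_1(x))],\dots,[v(z_r(x))]\bigr)\in\q .$$
The index $[\Gamma_{L(x)}:\Gamma_L]$ divides $[L(x):L]$, so $[L(x):L]D(x)$ is an integer. By (2.2.1) this integer is divisible by $e$ if $z(x)$ is degenerate.

\begin{claim}{3.2 Theorem}
Assume that $X$ has a trap of order $e$. For a closed point $x\in X_L$ set
$$I(x)=\begin{cases}[L(x):L]\,D(x)\bmod e&\text{if $x\in U_L$ and $\|x\|\leq 1$,}\\ 0&\text{otherwise.}\end{cases}$$
Then $I$ defines a homomorphism $\ch_0(X_L)\to\z/e$.
\end{claim}

\begin{demo}{3.2.1 Remark}
This is Weil reciprocity for the symbol $\{f,z_1,\dots,z_r\}$, restricted to a part of a curve. The model case is the map from the points of a Tate curve to its group of components. For a Stokes formula of this kind with real coefficients see \cite{CLD12}.
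\end{demo}

\begin{proof}
Let $C$ be the normalization of an integral curve in $X_L$ and $f\in L(C)^*$. We have to show that $I$ vanishes on the push forward of $\operatorname{div}f$. We may assume that $C$ meets $U_L$ and that $f$ is not algebraic over $L$. Discard those $g_j$ which vanish identically on $C$, and apply (2.4) to the functions
$$f,\ z_1,\dots,z_r,\ g_1,\dots,g_l .$$
We label the coordinates of the ambient space of $\mathcal T$ by these functions.

Take a directed edge with primitive vector $\nu$ and a point $w$ on it with coordinates in $\Lambda$. Set
$$\Theta=\det\begin{pmatrix}\nu_f&\nu_{z_1}&\cdots&\nu_{z_r}\\ [w_f]&[w_{z_1}]&\cdots&[w_{z_r}]\end{pmatrix}\in\q .$$
Moving $w$ along the edge adds multiples of the first row to the other rows, so $\Theta$ does not depend on $w$. We call $\mu\Theta$ the {\it flow} along the edge. It changes sign with the direction. By (2.4.1), the flows leaving a vertex add up to zero.

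Choose $0<\ell<1$ with $\ell\notin\Lambda$, and consider the polyhedron
$$P=\{w: w_{g_j}\geq\ell\text{ for every }j\}.$$
No vertex of $\mathcal T$ lies on $\partial P$. A coordinate which is constant on an edge has its value in $\Lambda$, so $\mathcal T\cap\partial P$ is finite. Therefore
\begin{equation}
\sum(\text{flows leaving $P$ through $\partial P$})+\sum(\text{flows along rays ending in $P$})=0.
\tag{3.2.2}
\end{equation}

\begin{claim}{3.2.3 Claim}
The flow along any edge which meets $\partial P$ is in $e\z$.
\end{claim}

Let $w$ be an intersection point, with $w_g=\ell$ for some $g=g_j$. Write $w=w^0+\lambda\nu$, where $w^0$ is a vertex of the edge. Then $\lambda\notin\Lambda$ and $\nu_g\neq 0$.

Let $\xi$ be one of the valuations in (2.4.3), and $E=(L(C),\xi)$. The generic point of $C$ gives a point $x\in U(E)$ with $\|x\|=T^{-\ell}$. By (3.1.1), $z(x)$ is degenerate.

The group $\Gamma_{L(g)}$ has basis $\ell,\tau_1,\dots,\tau_r$. It has finite index $i_\xi$ in $\Gamma_E$, and $i_\xi$ divides $n_\xi$. Write $\tau=\tau_1\wedge\dots\wedge\tau_r$. Then $\bigwedge^{r+1}\Gamma_E$ is generated by $i_\xi^{-1}\,\ell\wedge\tau$. Since $\ell\wedge\tau=\nu_g\,\lambda\wedge\tau$, we have
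$$\xi(f)\wedge\xi(z_1)\wedge\dots\wedge\xi(z_r)=\Theta\cdot\lambda\wedge\tau=\frac{\Theta}{\nu_g}\cdot\ell\wedge\tau .$$
By (2.2.1) the left side is in $e\bigwedge^{r+1}\Gamma_E$. Hence $i_\xi\Theta/\nu_g\in e\z$, and so $n_\xi\Theta/\nu_g\in e\z$. Summing over $\xi$ and using (2.4.3) gives $\mu\Theta\in e\z$. This proves the claim.

It remains to identify the second sum in (3.2.2). By (2.4.2), the ray determined by $y\in C$ ends in $P$ iff $v(g_j(y))>\ell$ for every $j$. Since the $g_j$ generate $\mathcal O(U)$, this means that $y$ maps to a point $x\in U_L$ with $\|x\|<T^{-\ell}$. The $z_i$ are units at such a point. Hence on this ray $\nu_{z_i}=0$, $w_{z_i}=v(z_i(x))$ and $\Theta=\nu_fD(x)$. So the second sum equals
$$\sum_y\ord_y(f)\,[L(y):L]\,D(x),$$
taken over all $y$ whose image $x$ lies in $U_L$ and satisfies $\|x\|<T^{-\ell}$. By (3.1.1), points with $T^{-\ell}\leq\|x\|\leq 1$ have degenerate $z(x)$, so $I(x)=0$ for them. Thus this sum is congruent modulo $e$ to the value of $I$ on the push forward of $\operatorname{div}f$. It is divisible by $e$ by (3.2.2--3).
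\end{proof}

\begin{claim}{3.3 Corollary}
If a smooth projective variety $X$ over $K$ has a trap of order $e$, then $e$ divides $\tor(X)$.
\end{claim}

\begin{proof}
We have $I(x_1)=1$, and $I(x_0)=0$ for any $x_0\in X(K)$. Thus $x_1-x_0\in\ch_0(X_L)$ can be killed only by multiples of $e$. Now use (1.7.1).
\end{proof}

\section{Equations of degree $2e$}

In this section we write down a polynomial of degree at most $2e$ in any number $N\geq 3$ of variables. Then we show that all nearby equations give traps.

\begin{demo}{4.1 Notation}
If $N\geq 5$, write $N=3s+2+h$ with $s\geq 1$ and $0\leq h\leq 2$. If $N=3,4$, set $s=0$ and $h=N-3$. The $N$ variables are
$$a_1,\dots,a_s,\quad c_1,\dots,c_s,\quad b_2,\dots,b_s,\quad u_1,u_2,\quad y_0,\dots,y_h .$$
Set $z=(a_1,\dots,a_s,u_1,u_2)$ and $r=s+2$. Define quadrics $q_j$ and monomials $M_j$ for $1\leq j\leq 2s-1$ by
$$\begin{array}{lll}
q_1=a_1c_1-1,&\quad M_1=1,&\\
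q_{2i-2}=b_i-a_{i-1}a_i,&\quad M_{2i-2}=c_{i-1}a_i&\quad(2\leq i\leq s),\\
q_{2i-1}=a_ic_i-1,&\quad M_{2i-1}=a_{i-1}&\quad(2\leq i\leq s).
\end{array}$$
There are none if $s=0$. For $1\leq i\leq h$, set $N_i=a_1u_i$ if $s\geq 1$ and $N_i=1$ if $s=0$.
\end{demo}

\begin{claim}{4.2 Lemma}
There are polynomials $P_j$ and $H_j$ of degree at most $2e$, with integer coefficients, such that $P_1=q_1^e$ and
$$P_j=M_jq_j^e+q_{j-1}H_j\quad\text{for }j\geq 2.$$
\end{claim}

\begin{proof}
The monomials of $M_{2i-2}q_{2i-2}^e$ are $c_{i-1}a_i\,b_i^{e-l}(a_{i-1}a_i)^l$ for $0\leq l\leq e$. For $l=0$ the degree is $e+2\leq 2e$. For $l\geq 1$ replace one factor $c_{i-1}a_{i-1}$ by $1$. This changes the monomial by a multiple of $q_{2i-3}$ and brings its degree down to $e+l\leq 2e$.

The only monomial of $M_{2i-1}q_{2i-1}^e$ of degree above $2e$ is $a_{i-1}a_i^ec_i^e$. Replace one factor $a_{i-1}a_i$ by $b_i$. This changes it by a multiple of $q_{2i-2}$ and brings its degree down to $2e$.

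In both cases the multiples have degree at most $2e+2$, so $\deg H_j\leq 2e$.
\end{proof}

\begin{demo}{4.3 Definition}
Set $R=T^{2e}$. Define powers $\delta_j,\lambda_j$ of $t$ by descending induction:
$$\delta_{2s-1}=t,\qquad\lambda_j=t^{-e-4}\delta_j^{-e},\qquad\delta_{j-1}=\lambda_j^{-1}t^{2e(2e+3)} .$$
Note that $|\delta_j|<1$. Let
\begin{align*}
G&=u_1+u_2+u_1^{e+1}+u_2^{e+1}+u_1\sum_{i=1}^s(a_i^e+c_i^e),\\
F&=\sum_j\lambda_jP_j+u_1u_2(y_0^e-y_0)+\sum_{i=1}^hN_iy_i^e+tG .
\end{align*}
Then $\deg F\leq 2e$.

A point of $E^N$ with $z_1\cdots z_r\neq 0$ is {\it in the box} if the following functions have absolute value at most 1 there:
\begin{equation}
t^{2e}\cdot(\text{any of the variables}),\qquad t^{2e}z_i^{-1},\qquad q_j/\delta_j .
\tag{4.3.1}
\end{equation}
\end{demo}

\begin{claim}{4.4 Proposition}
Let $E$ be a valued field and $x\in E^N$ a point in the box. Assume that $|F(x)|\leq R^{-3}$ and that $z(x)$ is not degenerate.

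Then all the functions (4.3.1) have absolute value at most $T^{-1}$ at $x$.
\end{claim}

\begin{proof}
All functions are evaluated at $x$. In the box we have $|u_1u_2|\geq R^{-2}$, $v(c_i)=-v(a_i)$ and
$$|\lambda_jq_{j-1}H_j|\leq R^{-2e-3}R^{2e}=R^{-3}.$$
Consider the following {\it principal terms}:
\begin{gather}
\lambda_jM_jq_j^e,\qquad u_1u_2y_0^e,\qquad N_iy_i^e;\tag{4.4.1}\\
t\cdot(\text{a monomial of }G).\tag{4.4.2}
\end{gather}
Their sum is $F+u_1u_2y_0-\sum_{j\geq 2}\lambda_jq_{j-1}H_j$. So its absolute value is at most $|u_1u_2|\max(1,|y_0|)$.

\begin{claim}{4.4.3 Claim}
The nonzero principal terms have pairwise different valuations.
\end{claim}

Let $A_1,\dots,A_s,U_1,U_2$ be the standard basis of $\z^r$. The valuation of a nonzero principal term is congruent modulo $e\Gamma_E$ to $v(z^\alpha)$, where $\alpha$ is read off from the following table.
$$\begin{array}{l|c|c|c|c|c|c}
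\text{monomial}&M_1&M_{2i-2}&M_{2i-1}&u_1u_2&N_i&\text{in }G\\ \hline
\alpha&0&A_i-A_{i-1}&A_{i-1}&U_1+U_2&A_1+U_i&U_1\text{ or }U_2
\end{array}$$
(If $s=0$, the first three columns are absent and $N_1$ has $\alpha=0$.) The difference of any two of these vectors has a coordinate equal to $\pm1$. Since $z$ is not degenerate, a term (4.4.1) cannot have the same valuation as another principal term.

The terms (4.4.2) have valuations $1+v(z^\beta)$ with pairwise different $\beta\in\z^r$. These valuations are different by (2.2.2). This proves the claim.

Therefore each principal term has absolute value at most $|u_1u_2|\max(1,|y_0|)$. Applied to $u_1u_2y_0^e$, this gives $|y_0|\leq 1$. Hence
\begin{equation}
|\text{every principal term}|\leq|u_1u_2| .\tag{4.4.4}
\end{equation}
We go through the terms one by one.
\begin{itemize}
\item $tu_1$ and $tu_2$ give $|u_1|,|u_2|\geq T^{-1}$.
\item $tu_1^{e+1}$ and $tu_2^{e+1}$ give $\max|u_i|^{e-1}\leq T$, so $|u_1|,|u_2|\leq T$.
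\item $tu_1a_i^e$ and $tu_1c_i^e$ give $|a_i|^e,|c_i|^e\leq T^2$. So $T^{-1}\leq|a_i|,|c_i|\leq T$, and therefore $|b_i|\leq T^2$.
\item $N_iy_i^e$ gives $|y_i|^e\leq T^2$.
\item Since $|M_j|\geq T^{-2}$, the term $\lambda_jM_jq_j^e$ gives $|q_j|^e\leq T^4|\lambda_j|^{-1}=T^{-e}|\delta_j|^e$.
\end{itemize}
As $T^2\leq R/T$, these are the required inequalities.
\end{proof}

\begin{demo}{4.5 A point in the box}
Substitute
$$z_i=t_i,\quad c_i=a_i^{-1},\quad b_i=a_{i-1}a_i,\quad y_1=\dots=y_h=0 .$$
For every $y_0\in L$ with $|y_0|\leq 1$ this is a point in the box. All the $q_j$ and $P_j$ vanish at it. Since $\tau_i<1/(e+2)$, we also have $|tG|<|u_1u_2|$. Thus $F/(u_1u_2)$ becomes a polynomial in $y_0$ over the valuation ring of $L$, with reduction $y_0^e-y_0$. This reduction has the simple root $0$ in every characteristic.
\end{demo}

\begin{demo}{4.6 Proof of (1.2)}
Let $2\leq e\leq d/2$. By (1.7.3) and (3.3), it is enough to find one smooth degree $d$ section of $Y_K$ which has a trap of order $e$.

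Set $N=\dim Y$. Pick $o\in Y(k)$ and affine coordinates $x_1,\dots,x_M$ centered at $o$, such that the tangent space of $Y$ at $o$ is $(x_{N+1}=\dots=x_M=0)$. There are polynomials
\begin{equation}
x_j+(\text{terms of degree}\geq 2)\in k[x_1,\dots,x_M],\qquad N<j\leq M,\tag{4.6.1}
\end{equation}
which vanish on $Y$ and define it near $o$.

Take $x_1/t^{2e+2},\dots,x_N/t^{2e+2}$ as the variables of (4.1). Then $F$ becomes a polynomial of degree at most $d$ on $\A^M_K$. By Bertini's theorem there is a polynomial $F'$ of degree $d$, with coefficients as close to those of $F$ as we like, which cuts out a smooth variety $X\subset Y_K$. We choose it so that all coefficients of $F'-F$ have absolute value at most $R^{-3}$.

Let $U=X\cap\A^M\cap(z_1\cdots z_r\neq 0)$. As generators of $\mathcal O(U)$ take the functions (4.3.1) together with $x_j/t$ for $j>N$.

Let $x\in U(E)$ satisfy $\|x\|\leq 1$. Then $|x_i|\leq T^{-2}$ for $i\leq N$ and $|x_j|\leq T^{-1}$ for $j>N$. By (4.6.1) we get $|x_j|\leq T^{-2}$, that is, $|x_j/t|\leq T^{-1}$. Furthermore $|F(x)|=|(F-F')(x)|\leq R^{-3}$. So (4.4) gives (3.1.1).

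Finally make the substitution (4.5). Consider $F'/(u_1u_2)$ and the polynomials (4.6.1) as equations in the unknowns $y_0,x_{N+1},\dots,x_M$. They have coefficients in the valuation ring of $L$. Their reductions vanish at the origin and have an invertible Jacobian there. By Hensel's lemma there is a solution in the maximal ideal. It specializes to $o$, hence it lies on $Y$, and it satisfies (3.1.2). \qed
\end{demo}

\section{Covers of $\p^m\times\p^{e-1}$}

To prove (1.4), take the polynomial $F$ of (4.3) with $N=m$ and add new variables $p_1,\dots,p_{e-1},w$. Set $p=p_1\cdots p_{e-1}$ and
$$\tilde F=F+p^{-1}\Bigl(w^e+tu_1\bigl(1+\textstyle\sum_ip_i^e\bigr)\Bigr).$$
We append the $p_i$ to the tuple $z$, so now $r=s+e+1$. The box is again defined by (4.3.1), with the enlarged lists of variables and of the $z_i$.

\begin{claim}{5.1 Proposition}
Proposition (4.4) holds for $\tilde F$.
\end{claim}

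\begin{proof}
Add $p^{-1}w^e$ to the terms (4.4.1). Add $tp^{-1}u_1$ and the $tp^{-1}u_1p_i^e$ to the terms (4.4.2).

In the vectors $\alpha$ of the new terms, the coordinates belonging to the $p_i$ are $-1$. For the old terms they are $0$. The vector of $p^{-1}w^e$ differs from the vector of the other new terms by $U_1$. The exponents $\beta$ of the terms (4.4.2) are still pairwise different. Thus (4.4.3) and (4.4.4) remain true, and so do the bounds on the old variables.

The new terms give
$$|p|\geq T^{-2},\qquad|p_i|^e\leq T^2|p|,\qquad|w|^e\leq T^2|p| .$$
Since $|p|\leq\max|p_i|^{e-1}$, the second inequality implies $|p_i|\leq T^2$. The first then gives $|p_i|\geq T^{2-2e}$, and the third gives $|w|\leq T^2$. As $T^{2e-2}\leq R/T$, we are done.
\end{proof}

\begin{demo}{5.2 Proof of (1.4)}
We have $p\tilde F=w^e+f$, where
$$f=pF+tu_1\bigl(1+\textstyle\sum_ip_i^e\bigr).$$
The polynomial $f$ has degree at most $2e$ in the $m$ old variables and degree at most $e$ in the $p_i$.

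In case (1.4.1), view the old variables and the $p_i$ as affine coordinates on $\p^m\times\p^{e-1}$. Replace $f$ by a nearby polynomial $f'$ of bidegree $(ae,e)$ which defines a smooth divisor. The corresponding cyclic cover $X$ is smooth, and it has an affine chart with equation $\Phi=w^e+f'$.

In case (1.4.2), view the $p_i$ and $w$ as affine coordinates on $\p^e$. Let $\Phi$ be a polynomial of bidegree $(c,e)$, close to $w^e+f$, which defines a smooth hypersurface $X\subset\p^m\times\p^e$.

In both cases the variables and $p^{-1}$ are bounded on the box. So we can choose $\Phi$ such that every term of $p^{-1}\Phi-\tilde F$ has absolute value at most $R^{-3}$ there. Let $U$ be the open subset $(z_1\cdots z_r\neq 0)$ of the chart $(\Phi=0)$, with the generators (4.3.1). Then (5.1) gives (3.1.1).

Make the substitution (4.5), with the enlarged tuple $z$ and with $w=0$. The new terms of $\tilde F$ have absolute value less than $|u_1u_2|$, because $\tau_i<1/(e+2)$. Hence $\Phi/(pu_1u_2)$ reduces to $y_0^e-y_0$, and Hensel's lemma gives (3.1.2). Thus $X$ has a trap of order $e$, and (1.4) follows from (3.3) and (1.7.3). \qed
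\end{demo}

\begin{thebibliography}{Fiammengo26}

\bibitem[BBPZ26]{BBPZ26} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka, Z.~Zhang, Stable irrationality of quartic hypersurfaces, arXiv:2611.15702.

\bibitem[BPR13]{BPR13} M.~Baker, S.~Payne, J.~Rabinoff, On the structure of non-Archimedean analytic curves, Contemp. Math. 605 (2013), 93--121.

\bibitem[BPR16]{BPR16} M.~Baker, S.~Payne, J.~Rabinoff, Nonarchimedean geometry, tropicalization, and metrics on curves, Algebr. Geom. 3 (2016), 63--105.

\bibitem[CL17]{CL17} A.~Chatzistamatiou, M.~Levine, Torsion orders of complete intersections, Algebra Number Theory 11 (2017), 1779--1835.

\bibitem[CLD12]{CLD12} A.~Chambert-Loir, A.~Ducros, Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich, arXiv:1204.6277.

\bibitem[CTP16]{CTP16} J.-L.~Colliot-Th\'el\`ene, A.~Pirutka, Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 371--397.

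\bibitem[Fiammengo26]{Fiammengo26} E.~Fiammengo, Hypersurfaces that are far from ruled, arXiv:2611.22972.

\bibitem[Hotchkiss26]{Hotchkiss26} J.~Hotchkiss, The rationality problem for hypersurfaces of degree at least five, arXiv:2610.10509.

\bibitem[Koll\'ar95]{Kollar95} J.~Koll\'ar, Nonrational hypersurfaces, J. Amer. Math. Soc. 8 (1995), 241--249.

\bibitem[Koll\'ar96]{Kollar96} J.~Koll\'ar, Nonrational covers of $\mathbb{CP}^m\times\mathbb{CP}^n$, arXiv preprint, June 1996.

\bibitem[LS24]{LS24} J.~Lange, S.~Schreieder, On the rationality problem for low degree hypersurfaces, preprint, 2024.

\bibitem[LX26]{LX26} J.~Liang, S.~Xu, Decompositions of the diagonal of complete intersections in products of projective spaces, arXiv:2611.18966.

\bibitem[NO22]{NO22} J.~Nicaise, J.~C.~Ottem, Tropical degenerations and stable rationality, Duke Math. J. 171 (2022), 3023--3075.

\bibitem[Ottem26]{Ottem26} J.~C.~Ottem, Very general quartic sixfolds are not stably rational, arXiv:2609.10231.

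\bibitem[Schreieder19]{Schreieder19} S.~Schreieder, Stably irrational hypersurfaces of small slopes, J. Amer. Math. Soc. 32 (2019), 1171--1199.

\bibitem[Schreieder21]{Schreieder21} S.~Schreieder, Torsion orders of Fano hypersurfaces, Algebra Number Theory 15 (2021), 241--270.

\bibitem[Totaro16]{Totaro16} B.~Totaro, Hypersurfaces that are not stably rational, J. Amer. Math. Soc. 29 (2016), 883--891.

\bibitem[Voisin15]{Voisin15} C.~Voisin, Unirational threefolds with no universal codimension 2 cycle, Invent. Math. 201 (2015), 207--237.

\end{thebibliography}

\end{document}
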